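\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cH{\mathcal H}
\def\cM{\mathcal M}\def\cR{\mathcal R}\def\cT{\mathcal T}\def\cV{\mathcal V}
\def\cZ{\mathcal Z}\def\h{\mathfrak h}
\def\sa{\mathsf a}\def\sB{\mathsf B}\def\sK{\mathsf K}\def\sV{\mathsf V}\def\sW{\mathsf W}
\def\p{\partial}\def\pb{\bar\partial}\def\wt{\widetilde}\def\vac{|0\rangle}
\def\ins{{\rm in}}\def\out{{\rm out}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}
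\DeclareMathOperator*{\res}{res}

\title{Tau-functions and the conformal bootstrap for $W_n$ at $c=n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the conformal bootstrap equations on the sphere for the algebra $W_n$ at central charge $c=n-1$, for every $n$ and for any number of generic fields. The correlation functions are averages, over the monodromy manifold, of the exponential of a generating function which relates a holomorphic and an antiholomorphic Fuchsian system with the same monodromy. Averaging over a compact torus gives a solution holomorphic in the momenta. It extends the known semi-degenerate structure constants of imaginary Toda theory to generic fields and their descendants. Averaging over unitary monodromies gives a second solution, with non-negative structure constants.
\end{abstract}

\tableofcontents

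\section{Introduction}

The conformal bootstrap \cite{BPZ} asks for single-valued correlation functions which expand, in every channel, over the same family of representations of a chiral algebra. For the Virasoro algebra with continuous spectrum the answer is Liouville theory. For $c>25$ this is a theorem \cite{GKRV} (see also \cite{BGKRX}). For $c\le1$ the structure constants were found in \cite{Sch,Zam}, and crossing symmetry was tested numerically in \cite{RS}. At $c=1$, Gavrylenko and Santachiara \cite{GS} derived it for four points from the Painlev\'e VI tau-function.

For $W_n$ with $n\ge3$, the symmetry algebra of Toda theory, the problem has remained open. The space of three-point blocks of three generic modules is infinite-dimensional, so infinitely many unknown functions replace the single structure constant. Formulas are known when one field is semi-degenerate \cite{FL,DEI,Cer}. For real coupling there is a probabilistic definition of the correlation functions \cite{CRV}, a conjectural formula for three primary fields \cite{MP}, and a proposal to label the blocks by flat connections \cite{CPT}. To our knowledge, no solution of the bootstrap equations containing three generic fields has been established at any central charge. In this paper we construct such solutions at $c=n-1$.

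Our starting point is the work of Bertola and Korotkin \cite{BK}. They fix the dependence of the isomonodromic tau-function on the monodromy data by treating it as a generating function, and they compute the symplectic form in toric coordinates. The first of these ideas gives our integrand and the second gives the cycle of integration.

\paragraph{Bootstrap equations.}
A {\it momentum} is a non-zero traceless matrix $L=\diag(\lambda_1,\dots,\lambda_n)$ whose entries do not differ by non-zero integers. It is {\it regular} if the entries are distinct. Regular momenta label the generic fields.

Let $\cF$ be the Fock space of $n$ pairs of free fermions, $\psi_a(x)\psi_b^*(y)\sim\delta_{ab}/(x-y)$, with vacuum $\vac$. The coefficients of the expansion in $x-y$ of
\begin{equation}\label{W}
\sW(x,y)=\sum_{a=1}^n(y/x)^{\lambda_a}\psi_a(x)\psi_a^*(y)-\frac n{x-y}
\end{equation}
generate the tensor product of a free boson and of $W_n$ with $c=n-1$ \cite{FKRW}. The boson decouples (Remark \ref{boson}). These currents act on the subspace $\cV_L\subset\cF$ of vectors fixed by the centralizer of $L$ in $GL_n$. For regular $L$ this is the sector $\cF^0$ in which all $n$ charges vanish, and it is irreducible \cite{FKRW}. The vacuum is primary, of weight $\frac12\tr L^2$. We put $\cH_L=\cV_L\otimes\cV_{-L}$, the second factor being antiholomorphic. The exchange of $\psi$ and $\psi^*$ turns this factor into $\cV_L$, so the spectrum is diagonal.

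A {\it puncture} is a triple $(t_j,\zeta_j,L_j)$, where $t_j\in\mathbb P^1$, $\zeta_j$ is a M\"obius coordinate vanishing at $t_j$, and $L_j$ is a momentum. A correlation function is a linear functional $\cZ$ on $\cH_{L_1}\otimes\dots\otimes\cH_{L_N}$. We require the following properties.
\begin{itemize}
\item[(B1)] {\it Crossing symmetry.} $\cZ$ is a smooth, single-valued, M\"obius invariant function of the unordered set of punctures. Its dependence on $\zeta_j$, for primary fields, is the factor $|\zeta_j'(t_j)|^{-\tr L_j^2}$.
\item[(B2)] {\it Ward identities.} Let $\sW_j$ act on the $j$th factor. For each $v$, the series $\cZ(\sW_j(x,y)v)\sqrt{dx\,dy}$ are the expansions in the coordinates $\zeta_j$ of a single series $\sum_{k\ge0}R_k(w)(z-w)^k\sqrt{dz\,dw}$, which has rational coefficients and is regular away from the punctures. For primary fields and $\zeta_j=z-t_j$, the derivative in $t_j$ is the insertion of the Virasoro generator $\mathsf L_{-1}$. The same holds in the antiholomorphic sector.
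\item[(B3)] {\it Factorization.} Let $z$ be a M\"obius coordinate such that the circle $|z|=1$ divides the punctures into an inner set $I$ and an outer set $J$. Suppose that each set has at least two elements and contains a regular momentum. Add the puncture $(\infty,1/z,-P)$ to $I$ and the puncture $(0,z,P)$ to $J$. Then
\begin{equation}\label{fact}
\cZ(v_I\otimes v_J)=\int dP\,\sum_e\cZ(e^\vee\otimes v_I)\,\cZ(e\otimes v_J),
\end{equation}
and the right-hand side converges absolutely. Here $e$ runs over the monomial basis of $\cH_P$, and $e^\vee\in\cH_{-P}$ is the dual basis for the invariant pairing.
\end{itemize}
We write $\h_\R$ for the space of real traceless diagonal matrices and $Q\subset\h_\R$ for the lattice of integer ones. The measure $dP$ gives $\h_\R/Q$ volume one.

\paragraph{Generating function.}
Consider a Fuchsian system and the local form of its solution,
\begin{equation}\label{fuchs}
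\frac{d\Psi}{dz}=A(z)\Psi,\qquad A(z)=\sum_{j=1}^N\frac{A_j}{z-t_j},\qquad
\Psi=\Phi_j\,\zeta_j^{L_j}C_j^{-1},\qquad G_j=\Phi_j(t_j).
\end{equation}
The monodromy matrices are $M_j=C_j\Lambda_jC_j^{-1}$, with $\Lambda_j=e^{2\pi iL_j}$, and are numbered so that $M_1\cdots M_N=1$. By \cite{BK}, the form $\sum\tr L_jG_j^{-1}dG_j$ is a potential for the symplectic form on the space of data $(C_j,L_j)$. The tau-function is obtained there by subtracting a second potential, which depends on a triangulation.

We take the second potential from the antiholomorphic system with the same data,
\begin{equation}\label{anti}
\wt\Psi=\wt\Phi_j\,\bar\zeta_j^{-L_j}C_j^{-1},\qquad \wt G_j=\wt\Phi_j(t_j).
\end{equation}
No triangulation is then needed. Theorem \ref{gen} gives a single-valued holomorphic function $\cT$ of the data such that
\begin{equation}\label{dT}
d\log\cT=\sum_{j=1}^N\tr L_j\big(G_j^{-1}dG_j-\wt G_j^{-1}d\wt G_j\big).
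\end{equation}
As a function of the $t_j$ it is a product of two tau-functions. Inserting descendants $v$ gives functions $\cA(v)$, with $\cA(\vac)=\cT$.

\paragraph{The analytic solution.}
If two of the momenta are regular, the monodromy manifold with fixed eigenvalues has a chart $(\C^*)^{2d}$ in which its volume form is logarithmic. Let $\langle f\rangle$ be the constant term of the Laurent expansion of $f$ in this chart.

\begin{mainthm}[see Sec.~\ref{secan} and Prop.~\ref{nonzero}]\label{A}
Let $n\ge2$. For $N\ge3$ punctures, at least two of them with regular momenta, put $\cZ(v)=\langle\cA(v)\rangle$. These functionals satisfy (B1)--(B3), where the integral is over $\h_\R+i\eta$ for any $\eta\in\h_\R$ with distinct entries. They are holomorphic in momenta with given multiplicities, and are non-zero for momenta in general position.
\end{mainthm}

Let $\mathbf C(L_1,L_2,L_3)$ be the correlation function of three primary fields at $0,1,\infty$, with coordinates $z$, $z-1$, $1/z$. For three generic fields, $\mathbf C=\langle\cT\rangle$ is an integral of Fredholm determinants over a torus of dimension $(n-1)(n-2)$. If one field is semi-degenerate, the torus is a point.

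\begin{mainthm}[see Sec.~\ref{secFL}]\label{B}
Let $L_1=\diag(\alpha_a)$ and $L_3=\diag(\beta_a)$ be regular, and let $L_2=\kappa(E_{11}-\frac1n)$. Put $\Upsilon(x)=\mathsf G(1+x)\mathsf G(1-x)$, where $\mathsf G$ is the Barnes function. Then
\begin{equation}\label{FL}
\mathbf C(L_1,L_2,L_3)=\frac{\prod_{a,b}\Upsilon(\alpha_a+\beta_b-\kappa/n)}
{\Upsilon(\kappa)\prod_{a<b}\Upsilon(\alpha_a-\alpha_b)\Upsilon(\beta_a-\beta_b)}.
\end{equation}
\end{mainthm}
Up to the normalization of the fields, this is the Fateev--Litvinov constant of imaginary Toda theory \cite{DEI} at $c=n-1$.

\paragraph{The unitary solution.}
For real regular momenta in general position put
\begin{equation}\label{Zu}
\cZ^u(v)=\prod_{j=1}^N\sigma(L_j)\int_{SU(n)^N}\delta(M_1\cdots M_N)\,\cA(v)\prod_jdC_j,\qquad
\sigma(L)=\prod_{a<b}|2\sin\pi(\lambda_a-\lambda_b)|,
\end{equation}
where $dC_j$ and $\delta$ refer to the Haar probability measure.

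\begin{mainthm}[see Sec.~\ref{secun}]\label{U}
The functionals $\cZ^u$ satisfy (B1)--(B3), where the integral is $\frac1{n!}\int_{\h_\R}dP$. Their values on primary fields are non-negative, and are positive exactly when $M_1\cdots M_N=1$ has a unitary solution.
\end{mainthm}

\paragraph{Earlier work.}
The closest work is \cite{GS}. The idea of integrating a product of two tau-functions over an invariant cycle is due to that paper, which treats both cycles for $n=2$, $N=4$ by means of the Painlev\'e VI connection constant. In higher rank the three-point tau-function depends on moduli and is not explicit, and our proof uses no connection constants.

The interpretation of the tau-function as a conformal block, and its expansion in a channel up to a factor depending on the monodromy, are due to \cite{ILT,GM,GL}. For $n=2$, Theorem \ref{U} gives the Runkel--Watts theory \cite{RW}. Its $W_n$ analogue was proposed as a limit of minimal models in \cite{Fre} and as a continuous orbifold in \cite{GaS}.

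We do not treat other central charges or surfaces of higher genus, and we make no uniqueness claim. The results are obtained in the following order.
\begin{enumerate}
\item We construct the global generating function $\cT$ (Sec.~\ref{secgen}).
\item We show that the constant term $\langle\,\cdot\,\rangle$ is invariant under the braid group and compatible with cutting the sphere (Sec.~\ref{sectoric}).
\item We prove a sewing formula for $\cA$, including its normalization (Sec.~\ref{secsew}).
\item We deduce the bootstrap equations for both solutions (Sec.~\ref{secboot}).
\item We prove \eqref{FL} and the non-vanishing statements (Sec.~\ref{secthree}).
\end{enumerate}

\section{Generating function of a pair of Fuchsian systems}\label{secgen}

\subsection{Determinant of a smooth connection}

This subsection recalls the determinant of Quillen and Polyakov--Wiegmann \cite{Qui,PW}, in a form valid for complex connections. See \cite{BGO} for its relation to the Malgrange form.

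Let $\sa$ be a smooth, compactly supported, $\mathfrak{sl}_n$-valued function on $\C$. The operator $\pb+\sa$ defines a holomorphic bundle $E$ of degree zero on $\mathbb P^1$. Let $\sK$ be the operator with kernel $1/(\pi(z-w))$. On a disc containing the support it belongs to the Schatten class $\mathfrak S_3$. Using the regularized determinant \cite{Sim}, put
\[
\tau(\sa)={\det}_3(1+\sK\sa)\,\exp\Big(-\frac1{2\pi}\int\tr(\sa\,\p f)\,d^2z\Big),
\qquad f(z)=\frac1\pi\int\frac{\sa(w)}{z-w}\,d^2w .
\]
This is an entire function of $\sa$.

\begin{proposition}
We have $\tau(\sa)\ne0$ if and only if $E$ is trivial. In that case, if $g$ is a global holomorphic frame, so that $\pb g+\sa g=0$, then
\begin{equation}\label{dtau}
\delta\log\tau=\frac1\pi\int\tr(\p g\,g^{-1}\delta\sa)\,d^2z .
\end{equation}
\end{proposition}
\begin{proof}
The kernel of $1+\sK\sa$ consists of the holomorphic sections vanishing at $\infty$. It is zero exactly when $E$ is trivial. In that case $(1+\sK\sa)^{-1}\sK$ has kernel $S/\pi$, where
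\begin{equation}\label{S}
S(z,w)=\frac{g(z)g(w)^{-1}}{z-w}.
\end{equation}
The variation of $\log\det_3$ is the trace of $[(1+\sK\sa)^{-1}\sK-\sK+\sK\sa\sK]\,\delta\sa$. The operator in brackets has kernel
\[
\frac{g(z)g(w)^{-1}-1+f(z)-f(w)}{\pi(z-w)} .
\]
This kernel is continuous, because $\pb g\,g^{-1}+\pb f=0$. On the diagonal it equals $(\p g\,g^{-1}+\p f)/\pi$. The term $\p f$ is cancelled by the variation of the exponential.
\end{proof}

Formula \eqref{dtau} is conformally invariant, and $\tau(0)=1$. Hence $\tau$ depends only on the form $\sa\,d\bar z$, and any point outside its support may be taken as $\infty$.

For a connection $\nabla=d+\wt\sa\,dz+\sa\,d\bar z$, define $\wt\tau(\wt\sa)$ and $\wt g$ by exchanging $z$ and $\bar z$. Put
\[
\widehat\cT(\nabla)=\tau(\sa)\,\wt\tau(\wt\sa)\exp\Big(\frac1\pi\int\tr(\sa\wt\sa)\,d^2z\Big),\qquad F=[\nabla_z,\nabla_{\bar z}].
\]

\begin{proposition}
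The function $\widehat\cT$ is gauge invariant. Where it is non-zero,
\begin{equation}\label{dThat}
\delta\log\widehat\cT=\frac1\pi\int\tr F\big(\delta\wt g\,\wt g^{-1}-\delta g\,g^{-1}\big)\,d^2z .
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{dtau}, the variation is $\frac1\pi\int\tr(\mathsf j\,\delta\sa+\wt{\mathsf j}\,\delta\wt\sa)$, where $\mathsf j=(\nabla_zg)g^{-1}$ and $\wt{\mathsf j}=(\nabla_{\bar z}\wt g)\wt g^{-1}$. We have
\[
\delta\sa=-\nabla_{\bar z}(\delta g\,g^{-1}),\qquad\delta\wt\sa=-\nabla_z(\delta\wt g\,\wt g^{-1}),\qquad
\nabla_{\bar z}\mathsf j=-F,\qquad\nabla_z\wt{\mathsf j}=F.
\]
Integration by parts gives \eqref{dThat}. For an infinitesimal gauge transformation, $\delta g\,g^{-1}=\delta\wt g\,\wt g^{-1}$. The group of gauge transformations constant near $\infty$ is connected, since $\pi_2(SL_n)=0$.
\end{proof}
Thus $\widehat\cT$ is defined for every smooth $SL_n$ connection on the sphere which is flat near some point.

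\subsection{Dependence on the monodromy data}

In this subsection the $L_j$ are arbitrary traceless diagonal matrices. The data $(C_j,L_j)$ define a flat bundle on the punctured sphere, with a multivalued flat frame $Y$. Near $t_j$ the frame $YC_je^{-iL_j\arg\zeta_j}$ is single-valued, and the connection form in it is $L_j(\pb-\p)\log|\zeta_j|$.

Inside a disc around $t_j$, replace $\log|\zeta_j|$ by a smooth real function $\ell_j(|\zeta_j|)$ which is constant near $t_j$. We obtain a smooth connection $\nabla$ on the sphere, with curvature
\[
\frac1\pi F\,d^2z=\sum_jL_j\,d\mu_j,\qquad d\mu_j=\frac{\Delta\ell_j}{2\pi}\,d^2z .
\]
Each $\mu_j$ is rotation invariant and has mass one. On the $j$th disc, $e^{-L_j\ell_j}$ is a holomorphic frame and $e^{L_j\ell_j}$ is an antiholomorphic frame. If $\widehat\cT\ne0$, then $\Psi=g^{-1}Y$ and $\wt\Psi=\wt g^{-1}Y$ have the form \eqref{fuchs}, \eqref{anti}, with
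\begin{equation}\label{Phi}
\Phi_j=g^{-1}e^{-L_j\ell_j},\qquad\wt\Phi_j=\wt g^{-1}e^{L_j\ell_j}.
\end{equation}

\begin{definition}
We put $\ \cT=\widehat\cT(\nabla)\exp\big(-\sum_j\tr L_j^2\int\ell_j\,d\mu_j\big)$.
\end{definition}

\begin{theorem}\label{gen}
The function $\cT$ is holomorphic in the data $(C_j,L_j)$ and independent of the $\ell_j$. It is unchanged when $C_j$ is multiplied on the right by a matrix commuting with $L_j$. Moreover:
\begin{enumerate}
\item[(a)] it satisfies \eqref{dT};
\item[(b)] it depends on $\zeta_j$ as in (B1), and for $\zeta_j=z-t_j$ and fixed data, $\p_{t_j}\log\cT=\frac12\res_{z=t_j}\tr A(z)^2$;
\item[(c)] $\cT\ge0$ if the $L_j$ are real and the $C_j$ are unitary;
\item[(d)] $\cT=1$ for the two punctures $(0,z,P)$, $(\infty,1/z,-P)$ with $C_1=C_2=1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $SL_n$ is simply connected, the frames on the discs extend to a smooth trivialization. Locally in the data, a partition of unity makes this trivialization depend holomorphically on them. This gives holomorphy. Invariance under the centralizer is gauge invariance.

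Substitute \eqref{Phi} into \eqref{dThat} and use the mean value property:
\begin{equation}\label{master}
\delta\log\widehat\cT=\sum_j\Big(2\int\tr L_j\,\delta(L_j\ell_j)\,d\mu_j
+\tr L_j\big(\Phi_j^{-1}\delta\Phi_j-\wt\Phi_j^{-1}\delta\wt\Phi_j\big)\Big|_{z=t_j}\Big).
\end{equation}
If the data and the $\ell_j$ vary while the $\zeta_j$ are fixed, Green's formula shows that the first term is $\delta(\tr L_j^2\int\ell_j\,d\mu_j)$. The functions $\Phi_j,\wt\Phi_j$ do not depend on the $\ell_j$. This proves (a) and the independence of the $\ell_j$.

Rescaling $\zeta_j$ by $c$ adds $\log|c|$ to $\ell_j$ and does not change $\nabla$, so it multiplies $\cT$ by $|c|^{-\tr L_j^2}$. If $\delta\zeta_j$ is a constant or a multiple of $\zeta_j^2$, the first term of \eqref{master} vanishes by rotational symmetry. For $\delta\zeta_j=b\zeta_j^2$ the second term vanishes too. For a translation, use $\p_{t_j}\Psi=-A_j\Psi/(z-t_j)$ and $\p_{t_j}\wt\Psi=0$. The point $t_k$ then contributes $\tr A_jA_k/(t_j-t_k)$ if $k\ne j$, and zero if $k=j$. This proves (b).

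In case (c) we can take $\wt\sa=-\sa^\dagger$. Then $\wt\tau=\bar\tau$ by \eqref{dtau}, and the other factors are positive. In case (d) we have $\Phi_j=\wt\Phi_j=1$. By (a), $\cT$ is independent of $P$, and it equals $1$ at $P=0$.
\end{proof}

\section{Toric coordinates and the invariant average}\label{sectoric}

From now on $N\ge3$ and $L_1,L_N$ are regular. Let $\cC_j$ be the conjugacy class of $\Lambda_j$, and put
\[
\cR=\{(M_j)\in\cC_1\times\dots\times\cC_N:\ M_1\cdots M_N=1\},\qquad\cM=\cR/PGL_n .
\]
The momenta are {\it in general position} if for no $0<k<n$ can one choose $k$ eigenvalues of each $\Lambda_j$ with total product $1$. Such momenta are dense. For them, all tuples in $\cR$ are irreducible and $\cM$ is a smooth affine variety of dimension $2d=\sum\dim\cC_j-2(n^2-1)$, connected if non-empty \cite{HLRV}.

Take the product of invariant volume forms on the $\cC_j$ and divide it by the Haar form twice, once for the equation and once for the quotient. This gives a holomorphic volume form $\Omega$ on $\cM$. Up to sign it is invariant under the braid moves $(M_j,M_{j+1})\mapsto(M_jM_{j+1}M_j^{-1},M_j)$.

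We write $T\subset SL_n$ for the diagonal torus and $\Delta_r$ for the leading principal minor of order $r$. On any algebraic torus, $\Omega_0$ denotes the form $\bigwedge d\log y_k$.

\subsection{Coordinates}

The following coordinates play the role which the Fock--Goncharov coordinates \cite{FG} have in \cite{BK}. We construct them directly in order to allow multiple eigenvalues.

\begin{lemma}\label{class}
Let $\Lambda\in T$ be non-scalar, with equal entries adjacent, and let its class $\cC$ have dimension $2l$. There are an open embedding $X:(\C^*)^{2l}\to\cC$, with coordinates $(x_k,m_k)$, and a partition of $\{1,\dots,l\}$ into non-empty sets $K_1,\dots,K_{n-1}$, such that:
\begin{enumerate}
\item[(i)] $\Delta_r(X)=\Delta_r(\Lambda)\prod_{k\in K_r}m_k$;
\item[(ii)] the invariant volume form is a constant times $m_1\cdots m_l\,\Omega_0$;
\item[(iii)] conjugation by $T$ fixes the $m_k$ and multiplies the $x_k$ by roots which generate the root lattice.
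\end{enumerate}
\end{lemma}
\begin{proof}
Let $U^\pm$ be the upper and lower block unipotent groups for the blocks of $\Lambda$. The map $X=u_-^{-1}\Lambda u_+u_-$ is an open embedding of $U^-\times U^+$ into $\cC$. The volume form pulls back to a constant times $du_-du_+$, because it has no zeros on this affine space.

Let $w=s_{i_1}\cdots s_{i_l}$ be a reduced word for the permutation such that the roots of $U^+$ are exactly the positive roots made negative by $w^{-1}$. Put $K_r=\{k:i_k=r\}$. These sets are non-empty because the highest root occurs in $U^+$.

Let $B_i(p)$ be the identity matrix with the block $\left(\begin{smallmatrix}p&-1\\1&0\end{smallmatrix}\right)$ in rows and columns $i,i+1$, and let $\dot w=\prod_kB_{i_k}(0)$. The formula $u_+=B_{i_1}(p_1)\cdots B_{i_l}(p_l)\dot w^{-1}$ is the usual parametrization of $U^+$ by root subgroups. Let $u_-$ be the transpose of the same expression in variables $q_k$. Then $u_+u_-=Y_1$, where
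\[
Y_{l+1}=1,\qquad Y_k=B_{i_k}(p_k)\,Y_{k+1}\,B_{i_k}(q_k)^{\sf t}.
\]
The $k$th step changes only one leading minor, namely $\Delta_{i_k}$. It multiplies it by
\[
m_k=(p_k+c_k)(q_k+c_k')+c_k'',
\]
where $c_k,c'_k,c''_k$ are polynomials in the entries of $Y_{k+1}$ and in $\Delta_{i_k}(Y_{k+1})^{-1}$. Put $x_k=p_k+c_k$.

By descending induction on $k$, the leading minors of $Y_k$ are monomials in the $m$'s, and $p_k,q_k$ are Laurent polynomials in the new variables. This gives the embedding and (i). Modulo differentials of later variables, $dp_k\wedge dq_k=dx_k\wedge dm_k/x_k$, which gives (ii).

Conjugation by $T$ multiplies $p_k$ by the corresponding root and $q_k$ by its inverse. It conjugates each $Y_k$ by a diagonal matrix, so it fixes $m_k$. Therefore $x_k=\p m_k/\p q_k$ transforms like $p_k$. The roots of $U^+$ generate the root lattice, which proves (iii).
\end{proof}

Take such a matrix $X_j\in\cC_j$ for each $1<j<N$. Write $X_j=b_ju_j$, with $b_j$ lower triangular and $u_j$ upper unipotent. By (i), both factors are Laurent polynomials. Put
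\begin{equation}\label{chart}
\begin{gathered}
M_j=(u_{j-1}\cdots u_2)^{-1}X_j\,(u_{j-1}\cdots u_2),\qquad 1<j<N,\\
M_1^{-1}=b_2\cdots b_{N-1}\Lambda_N,\qquad M_N^{-1}=\Lambda_N^{-1}u_{N-1}\cdots u_2 .
\end{gathered}
\end{equation}
Then $M_1\cdots M_N=1$, and $M_N$ is upper triangular with diagonal $\Lambda_N$. The lower triangular matrix $M_1$ has diagonal $\Lambda_1$ if
\begin{equation}\label{constr}
\prod_{1<j<N}\ \prod_{k\in K_r^{(j)}}m_k^{(j)}=\Delta_r(\Lambda_1\cdots\Lambda_N)^{-1},\qquad r=1,\dots,n-1 .
\end{equation}
Solve each of these equations for one variable. Using (iii), restrict the $x$'s to a subtorus complementary to the orbits of $T$. We obtain a regular map $\phi:(\C^*)^{2d}\to\cR$, whose entries are Laurent polynomials in the eigenvalues as well.

\begin{proposition}\label{vol}
For momenta in general position, $\phi$ induces an open embedding into $\cM$, and $\phi^*\Omega=c\,\Omega_0$. Suppose that the forms on $\cC_1$ and $\cC_N$ come from a fixed invariant form on $SL_n/T$. Then the constant $c$, as a function of $\Lambda_1,\Lambda_N$, is a monomial divided by $V(\Lambda_1)V(\Lambda_N)$, where $V$ is the Vandermonde determinant.
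\end{proposition}
\begin{proof}
The ordered eigenvalues determine flags invariant under $M_1$ and $M_N$. Where these flags are opposite, they define an equivariant map from $\cC_1\times\cC_N$ to $SL_n/T$. Its fibre over the base point consists of the pairs $M_1=n_-\Lambda_1n_-^{-1}$, $M_N=n_+\Lambda_Nn_+^{-1}$, with $n_\pm$ unipotent triangular. Only $T$ acts on this fibre, and the $X_j$ are recovered successively from the $M_j$. Hence $\phi$ is injective as a map to $\cM$. The dimensions agree, so it is an open embedding.

The form induced on the fibre has no zeros. It is therefore a multiple of $dn_-dn_+$, by a factor independent of the eigenvalues. The Jacobian of the passage from $n_\pm$ to the unipotent parts of $M_1,M_N$ is $V(\Lambda_1)V(\Lambda_N)$ times a monomial.

The equation $M_2\cdots M_{N-1}=M_1^{-1}M_N^{-1}$ determines these unipotent parts and imposes \eqref{constr}. In Gauss coordinates $u_-Hu_+$, the Haar form is $du_-\,d\log H\,du_+$ times a monomial in $H$, and here $H=(\Lambda_1\Lambda_N)^{-1}$. What remains of $\Omega$ is the product of the forms on $\cC_2,\dots,\cC_{N-1}$, divided by $d\log H$ and by the action of $T$.

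The map $(X_j)\mapsto(M_j)$ preserves this product, since each $X_j$ is conjugated by a function of the previous ones. By \eqref{constr}, the product of all the factors $m_k^{(j)}$ in Lemma \ref{class}(ii) is a monomial in the eigenvalues. The claim follows.
\end{proof}

\subsection{Invariance of the constant term}

\begin{definition}
For a conjugation invariant holomorphic function $f$ on $\cR$, let $\langle f\rangle$ be the mean of $f\circ\phi$ over the torus $|y_1|=\dots=|y_{2d}|=1$.
\end{definition}

For the rest of this section the momenta are in general position. The next lemma extends the usual argument that mutations preserve constant terms \cite{ACGK}.

\begin{lemma}\label{compare}
Let $\chi:(\C^*)^{2d}\dashrightarrow\cM$ be a rational map such that $\chi^*\Omega$ is a non-zero monomial times $\Omega_0$. Then every non-empty open cone in $\R^{2d}$ contains a point $\xi$ with the following property: $\chi$ is regular on the torus $\log|y|=\xi$, and for every $f$ the mean of $f\circ\chi$ over this torus is $\langle f\rangle$.
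\end{lemma}
\begin{proof}
Since $\cM$ is irreducible, $\vartheta=\phi^{-1}\chi$ is a dominant rational map between tori. The form $\vartheta^*\Omega_0=\bigwedge d\log\vartheta_k$ has at most simple poles along $y_k=0$ and $y_k=\infty$. Hence the monomial is constant, and $\vartheta^*\Omega_0=c\,\Omega_0$ with $c\ne0$.

Take $\xi$ far along a generic ray of the cone. On the corresponding torus, one monomial dominates in the numerator and in the denominator of each $\vartheta_k$. So $\vartheta$ maps this torus into $(\C^*)^{2d}$, where its image is homologous to $k$ times the unit torus for some $k\in\Z$. The form $(f\circ\phi)\,\Omega_0$ is closed. Therefore $c$ times the mean of $f\circ\chi$ equals $k\langle f\rangle$. Taking $f=1$ gives $k=c$.
\end{proof}

Apply the lemma to a second chart of the form \eqref{chart}.

\begin{corollary}\label{inv}
The average $\langle f\rangle$ does not depend on the generators of the fundamental group, on the choice of the two regular punctures, or on the ordering of the eigenvalues.
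\end{corollary}

\subsection{Cutting the sphere}

Let $2\le k\le N-2$ and let $\Lambda\in T$ have distinct entries. Consider the chart $\phi'(\Lambda,y')$ for tuples $(M_1,\dots,M_k,M')$, where $M'$ has eigenvalues $\Lambda^{-1}$. Consider also the chart $\phi''(\Lambda,y'')$ for tuples $(M'',M_{k+1},\dots,M_N)$, where $M''$ has eigenvalues $\Lambda$.

Conjugate the two tuples by the unipotent triangular matrices which make $M'=\Lambda^{-1}$ and $M''=\Lambda$. Then conjugate the first tuple by a {\it twist} $s\in T$. This produces a point $\chi(\Lambda,s,y',y'')\in\cR$.

\begin{proposition}\label{cut}
Let $\eta\in\h_\R$ have distinct entries. Then $\langle f\rangle$ is the mean of $f(\chi(e^{2\pi iP},s,y',y''))$ over $P\in(\h_\R+i\eta)/Q$ and over the unit tori in $s,y',y''$.
\end{proposition}
\begin{proof}
Use $M=M_1\cdots M_k$ as a variable. By Weyl's formula, its Haar form is a monomial times $V(\Lambda)^2\,d\log\Lambda$ times the form on $SL_n/T$. Thus, up to a monomial in $\Lambda$,
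\[
\chi^*\Omega=V(\Lambda)^2\,d\log\Lambda\wedge d\log s\wedge\phi'^*\Omega'\wedge\phi''^*\Omega'' .
\]
By Proposition \ref{vol} the Vandermonde factors cancel. Hence Lemma \ref{compare} applies to the cone in which the $|\Lambda_a|$ are ordered as prescribed by $\eta$. The map $\chi$ is regular over this whole cone, so the mean is the same for all its points.
\end{proof}

\begin{lemma}\label{exist}
The function $\cT$ does not vanish identically on $\cM$.
\end{lemma}
\begin{proof}
A non-scalar matrix is conjugate to a matrix with any prescribed diagonal of the same trace \cite{Fil}. So we can choose $A_j$ conjugate to $L_j$, for $1<j<N$, such that their sum has diagonal $-L_1-L_N$. Write this sum as $-A_1-A_N$, with $A_1$ lower and $A_N$ upper triangular, having diagonals $L_1$ and $L_N$. The monodromy of \eqref{fuchs} is then a point of $\cM$ at which $\tau\ne0$. In the same way $\wt\tau\not\equiv0$, and $\cM$ is connected.
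\end{proof}

\section{Descendants and sewing}\label{secsew}

\subsection{Fermionic blocks}

Suppose that $E$ is trivial. Choose holomorphic frames at the punctures; for our data these are $e^{-L_j\ell_j}$. Define a functional $\sB$ on the graded tensor product $\cF^{\otimes N}$ by Wick's rule. The contraction of $\psi$ with $\psi^*$ is the kernel $S(z,w)\sqrt{dz\,dw}$ of \eqref{S}, expanded in the local frames and coordinates, and $\sB(\vac)=1$. By the residue theorem,
\begin{equation}\label{lin}
\sB\circ\sum_j\res_{t_j}\psi^*f=0,\qquad\sB\circ\sum_j\res_{t_j}f^*\psi=0
\end{equation}
for all meromorphic spinors $f$ and $f^*$, with values in $E$ and $E^*$, which have poles only at the punctures. These spinors can have arbitrary principal parts. Hence \eqref{lin} allows one to replace creation operators by annihilation operators, and every functional satisfying \eqref{lin} is a multiple of $\sB$.

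\begin{lemma}\label{entire}
Let $\sa$ vanish near the punctures, and let the frames there be constant. Then $\tau\,\sB(v)$ extends to an entire function of $\sa$.
\end{lemma}
\begin{proof}
We have $S/\pi=\sK-\sK(1+\sa\sK)^{-1}\sa\sK$. So $\sB(v)$ is a linear combination of minors of a finite matrix whose entries are matrix elements of $(1+\sa\sK)^{-1}$. Such a minor becomes entire after multiplication by $\det_3(1+\sa\sK)$. To see this, expand the regularized determinant of a finite rank perturbation of $1+\sa\sK$ in the coefficients of the perturbation.
\end{proof}

Define $\wt\sB$ in the same way from the antiholomorphic data, and put
\[
\cA(v\otimes\wt v)=\cT\,\sB(v)\,\wt\sB(\wt v).
\]
This is holomorphic in the data. On $\bigotimes\cH_{L_j}$ it does not depend on the choice of the $C_j$ for given $M_j$, nor on the signs of the $\sqrt{d\zeta_j}$. It is then an invariant holomorphic function on $\cR$, determined by the flat bundle and the punctures.

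\begin{proposition}\label{ward}
At each point of $\cR$ where $\cT\neq0$, the functional $\cA$ satisfies (B2). The orders of the poles are bounded independently of the point.
\end{proposition}
\begin{proof}
In the global frame $g$, Wick's rule gives
\[
\sB\big(\psi(z)\psi^*(w)v\big)=\frac{\sB(v)}{z-w}\,\mathbf 1+R(z,w),
\]
where $R$ is a rational matrix with poles only at the punctures. By \eqref{W} and \eqref{fuchs}, $\sB(\sW_jv)$ is the expansion at $t_j$ of
\[
\tr\Big[\Psi(w)\Psi(z)^{-1}\Big(\frac{\sB(v)}{z-w}+R(z,w)\Big)\Big]-\frac{n\,\sB(v)}{z-w}.
\]
This expression does not depend on $j$. The Taylor coefficients of $\Psi(w)\Psi(z)^{-1}$ at $z=w$ are differential polynomials in $A(w)$, so they are rational with poles at the punctures. For $v=\vac$ the expression begins with $\frac12(z-w)\tr A(w)^2$. Hence the statement about $\mathsf L_{-1}$ is Theorem \ref{gen}(b).
\end{proof}

\subsection{Sewing formula}

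Take a circle as in (B3), along which the monodromy is $e^{2\pi iP}$. Near the circle choose a frame in which the connection form is $P(\pb-\p)\log|z|$. The inner and outer spheres of (B3) then carry monodromy data, with functionals $\cA_P^\ins$ and $\cA_P^\out$. The invariant pairing on $\cF$ is the block of the two-punctured sphere of Theorem \ref{gen}(d). The monomial basis $e$ is taken to be orthonormal; the dual basis $e^\vee$ is again monomial, up to phases.

\begin{theorem}\label{sew}
For even vectors $v_I,v_J$,
\begin{equation}\label{sewA}
\cA(v_I\otimes v_J)=\sum_e\cA_P^\ins(e^\vee\otimes v_I)\,\cA_P^\out(e\otimes v_J),
\end{equation}
where $e$ runs over the monomial basis of $\cF\otimes\cF$. The series converges absolutely, and uniformly on compact sets of data.
\end{theorem}
\begin{proof}
Let $\sa^\ins,\sa^\out,\sa^0$ correspond to the inner, the outer and the two-punctured sphere. We choose them so that $\sa+\sa^0=\sa^\ins+\sa^\out$ and $\sa^0$ is supported in a thin annulus around the circle. After a common gauge transformation all four vanish near one point, so their determinants are defined. It suffices to prove the chiral identity
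\begin{equation}\label{chiral}
\tau(\sa^0)\,\tau(\sa)\,\sB(v_I\otimes v_J)=\tau(\sa^\ins)\,\tau(\sa^\out)\sum_{e\in\cF}\sB^\ins(e^\vee\otimes v_I)\,\sB^\out(e\otimes v_J).
\end{equation}
Indeed, multiply it by its antiholomorphic counterpart. The exponential factors in $\cT$ are local and cancel between the two sides, and Theorem \ref{gen}(d) gives \eqref{sewA}. We prove \eqref{chiral} for arbitrary $\sa$ on the two sides of the circle, assuming first that all four determinants are non-zero.

{\it Proportionality.} This step is the standard sewing of free fermions \cite{Seg}. Put $\sV v_I=\sum_e\sB^\ins(e^\vee\otimes v_I)\,e$. Then \eqref{lin} for the inner sphere reads
\begin{equation}\label{intertw}
\Big(\frac1{2\pi i}\oint_{|z|=1}\psi^*f\Big)\sV=\sV\sum_{j\in I}\res_{t_j}\psi^*f,
\end{equation}
and similarly for $f^*$. The expansions of $S^\ins$ at $\infty$ and of $S^\out$ at $0$ converge beyond the circle, so their coefficients decay geometrically. Consequently $\sV v_I$ belongs to the Hilbert completion of $\cF$, and $\sB^\out(\,\cdot\otimes v_J)$ is a bounded functional. Both statements hold locally uniformly in $\sa$.

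The operator $\oint\psi^*f$ is bounded by a constant times the $L^2$ norm of $f$. A meromorphic spinor on the sewn sphere can be approximated on each side by meromorphic spinors of that side, by truncating a Taylor series in the global frame. So $\sB^\out\circ(\sV\otimes1)$ satisfies \eqref{lin} for the sewn sphere. Therefore
\begin{equation}\label{prop}
\sB^\out\circ(\sV\otimes1)=D\,\sB,\qquad D=\sB^\out(\sV\vac).
\end{equation}

{\it The constant.} Vary $\sa$ outside the circle. Then
\[
\delta S^\out(z,w)=-\frac1\pi\int S^\out(z,x)\,\delta\sa(x)\,S^\out(x,w)\,d^2x .
\]
Let $\sB^\out_{x,y}(e)$ be the matrix given by Wick's rule with two further fields $\psi(x)\psi^*(y)$, their mutual contraction being omitted. The last formula gives
\[
\delta\sB^\out(e)=\frac1\pi\int\tr\big(\delta\sa(x)\,\sB^\out_{x,x}(e)\big)\,d^2x.
\]
Applying \eqref{prop} with two extra punctures at $x$ and $y$, we find $\sB^\out_{x,y}(\sV\vac)=D\,(S-S^\out)(x,y)$. Hence, by \eqref{dtau},
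\[
\delta\log D=\frac1\pi\int\tr\big(\delta\sa(x)\,(S-S^\out)(x,x)\big)\,d^2x=\delta\log\frac{\tau(\sa)}{\tau(\sa^\out)} .
\]
If $\sa^\out=\sa^0$, then $\sa=\sa^\ins$ and $D=1$. Integrating along the complex line through $\sa^0$ and $\sa^\out$, we get
\[
D=\frac{\tau(\sa)\,\tau(\sa^0)}{\tau(\sa^\ins)\,\tau(\sa^\out)},
\]
which is \eqref{chiral}.

{\it Vanishing determinants.} On the same line the zeros of $\tau(\sa^\out)$ are isolated. Each component of the vector $\big(\tau(\sa^\out)\sB^\out(e\otimes v_J)\big)_e$ is entire, by Lemma \ref{entire}. By the maximum principle, the $\ell^2$ norms of its tails tend to zero locally uniformly near the zeros as well. The same holds for the inner sphere. The Cauchy--Schwarz inequality gives the asserted convergence, and \eqref{chiral} extends by continuity.
\end{proof}

\subsection{Averaging over the twist}

\begin{proposition}\label{twist}
Let $P$ be a regular momentum, and let the momenta of all three spheres be in general position. For $v_I\otimes v_J\in\bigotimes\cH_{L_j}$, the mean of $\cA(v_I\otimes v_J)$ over unitary twists $s$ equals
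\begin{equation}\label{unfold}
\sum_{m\in Q}\ \sum_{e\in\cH_{P+m}}\cA_{P+m}^\ins(e^\vee\otimes v_I)\,\cA_{P+m}^\out(e\otimes v_J).
\end{equation}
This series is, term by term, a subseries of \eqref{sewA}.
\end{proposition}
\begin{proof}
For $m\in Q$, let $\Sigma_m$ be an even unitary operator on $\cF$ such that
\[
\Sigma_m\psi_a(z)\Sigma_m^{-1}=z^{m_a}\psi_a(z),\qquad\Sigma_m\psi^*_a(z)\Sigma_m^{-1}=z^{-m_a}\psi^*_a(z).
\]
It permutes the monomial basis up to phases. Only vectors of total charge zero contribute to \eqref{chiral}, and they form the space $\bigoplus_{m\in Q}\Sigma_m\cF^0$.

The twist changes the frame of the inner sphere at $\infty$ by the constant matrix $s$. It therefore multiplies the terms from $\Sigma_m\cF^0\otimes\Sigma_{m'}\cF^0$ by $s^{\pm(m+m')}$, with a sign independent of $m,m'$. The mean retains exactly the terms with $m'=-m$.

Now apply Theorem \ref{sew} to the same flat bundle, with the logarithm $P+m$ in place of $P$. On the circle, the holomorphic frame is multiplied by $z^{-m}$ and the antiholomorphic frame by $\bar z^{m}$. The spaces of meromorphic spinors do not change.

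Suppose that all the determinants involved are non-zero. By the uniqueness in \eqref{lin} and \eqref{intertw}, $\Sigma_m\sV_{P+m}$ is proportional to $\sV_P$, and $\sB^\out_{P+m}\Sigma_m^{-1}$ is proportional to $\sB^\out_P$. The antiholomorphic blocks are related in the same way by $\Sigma_{-m}$. Hence the term $e$ of the series for $P+m$ is a constant times the term $(\Sigma_m\otimes\Sigma_{-m})e$ of the series for $P$. The constant does not depend on $e,v_I,v_J$. It equals $1$, because for primary fields both series have the sum $\cT\neq0$.

By Lemma \ref{exist}, the determinants are non-zero on a dense set of data. The equality of the terms extends by continuity.
\end{proof}

\section{Bootstrap equations}\label{secboot}

\subsection{The analytic solution}\label{secan}

We now prove Theorem \ref{A}, except for the non-vanishing, which is Proposition \ref{nonzero}.

The chart \eqref{chart} and the functions $\cA(v)$ depend holomorphically on momenta with given multiplicities. So does $\cZ(v)=\langle\cA(v)\rangle$. For momenta in general position it is independent of the chart, by Corollary \ref{inv}. By continuity this is true for all momenta. The function $\cA(v)$ depends only on the flat bundle and on the punctures. Hence $\cZ$ is single-valued and symmetric, and Theorem \ref{gen}(b) completes the proof of (B1).

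Property (B2) is a linear condition, and it is closed once the orders of the poles are bounded. It therefore follows from Proposition \ref{ward} and Lemma \ref{exist} by continuity and averaging.

For (B3), choose the generators so that $I=\{1,\dots,k\}$, the momenta $L_1,L_N$ are regular, and $M_1\cdots M_k$ is the monodromy along the circle. Assume first that the $L_j$ are in general position, and compute $\cZ$ by Proposition \ref{cut}. Every $P\in\h_\R+i\eta$ is a regular momentum.

The mean over $s$ is given by \eqref{unfold}; by continuity this holds for all such $P$. The series converges absolutely and uniformly, so it can be integrated term by term. In each term the first factor depends only on $y'$ and the second only on $y''$. Their means are the correlation functions of the two smaller spheres. Thus
\[
\cZ(v_I\otimes v_J)=\int_{(\h_\R+i\eta)/Q}dP\,\sum_{m\in Q}\ \sum_{e\in\cH_{P+m}}\cZ(e^\vee\otimes v_I)\,\cZ(e\otimes v_J).
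\]
The sum over $m$ unfolds the integral to $\h_\R+i\eta$, which gives \eqref{fact}. The convergence is locally uniform in the $L_j$, so the assumption of general position can be dropped. \qed

\begin{remark}\label{boson}
Let $\mathsf J_k$ be the modes of the current $\sW(x,x)$. The vectors of $\cV_L$ killed by all $\mathsf J_k$ with $k\ge0$ form a $W_n$-module $\cV_L'$, and $\cV_L=\cV_L'\oplus\sum_{k>0}\mathsf J_{-k}\cV_L$. Suppose that all the other states lie in the subspaces $\cV'_{L_j}$. The Ward identity with the test function $\zeta^{-k}$ then shows that a state $\mathsf J_{-k}e$ has zero correlation function. Hence \eqref{fact} closes on these subspaces, and we obtain a solution for $W_n$ alone.
\end{remark}

\subsection{The unitary solution}\label{secun}

We prove Theorem \ref{U}. All tuples are irreducible, so $1$ is a regular value of $M_1\cdots M_N$ on $SU(n)^N$. The measure in \eqref{Zu} is therefore a smooth positive measure on a compact manifold. It is invariant under braid moves, and (B1), (B2) follow as above.

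The unitary classes form a totally real submanifold of $\cM$ of real dimension $2d$, possibly empty. A proper analytic subset of $\cM$ meets it in a set of measure zero. With Lemma \ref{exist} and Theorem \ref{gen}(c), this proves the statement on positivity.

For the same reason we may discard the tuples for which $M=M_1\cdots M_k$ has a multiple eigenvalue, or for which the momenta of a smaller sphere are not in general position. On the remaining set write
\[
\delta(M_1\cdots M_N)=\int_{SU(n)}dM\,\delta(M_1\cdots M_kM^{-1})\,\delta(MM_{k+1}\cdots M_N).
\]
By Weyl's formula, $dM=\frac1{n!}\sigma(P)^2\,dP\,dC$ for $M=Ce^{2\pi iP}C^{-1}$ and $P\in\h_\R/Q$. The measure thus becomes the product of $\frac1{n!}dP$, of the Haar measure for the twist, and of the measures \eqref{Zu} of the two smaller spheres. Proposition \ref{twist} and the periodicity of $\sigma$ give \eqref{fact}. The convergence is absolute because the measure is finite and \eqref{sewA} converges uniformly on the compact set of unitary data. \qed

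\section{Three-point functions}\label{secthree}

\subsection{One semi-degenerate field}\label{secFL}

We prove Theorem \ref{B}. Here $d=0$, so $\mathbf C=\cT$, and we integrate \eqref{dT}. A related computation for the chiral tau-function is in \cite{GIL}. By analyticity we may take real parameters in general position, with $\kappa$ near $\frac12$ and $\alpha_a,\beta_a$ small.

Put $b_a=\kappa/n-\beta_a$. Take $A_1=L_1$ and $A_2=uv^{\sf t}-\kappa/n$, where $A_1+uv^{\sf t}$ has eigenvalues $b_a$. This condition means
\begin{equation}\label{resolv}
1-v^{\sf t}(x-A_1)^{-1}u=\big(1+v^{\sf t}(x-A_1-uv^{\sf t})^{-1}u\big)^{-1}=\prod_a\frac{x-b_a}{x-\alpha_a}.
\end{equation}
It determines the system up to conjugation. We can therefore take $-A_j$ as the residues of the antiholomorphic system.

The matrix $h=\Psi\wt\Psi^{-1}$ is single-valued. Let $O_j\in SL_n$ diagonalize $A_j$. Then $G_j\wt G_j^{-1}=O_jD_jO_j^{-1}$, where $D_j$ commutes with $L_j$ and $\det D_j=1$. The matrices $O_j$ cancel in \eqref{dT}, which becomes
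\begin{equation}\label{dC}
d\log\cT=\sum_a\alpha_a\,d\log D_{1,a}+\kappa\,d\log D_{2,1}-\sum_ab_a\,d\log D_{3,a}.
\end{equation}
Here $D_{j,a}$ are diagonal entries. A common factor in them drops out, since $\sum\alpha_a+\kappa=\sum b_a$.

Put $\theta=z\p_z$. By \eqref{resolv}, the function $y=|z-1|^{2\kappa/n-2}v^{\sf t}hu$ satisfies
\[
\prod_a(\theta-\alpha_a)\,y=z\prod_a(\theta+1-b_a)\,y
\]
and the same equation in $\bar z$. The monodromy is irreducible, so a single-valued solution is unique up to a factor. One such solution is the convolution on $\C^*$, for the measure $d^2z/(\pi|z|^2)$, of the $n$ functions
\[
|z|^{2\alpha_a}|1-z|^{2(b_a-\alpha_a-1)}\big/\gamma(b_a-\alpha_a),\qquad\gamma(x)=\Gamma(x)/\Gamma(1-x).
\]
By the complex beta integral, its integral against $|z|^{-2x}$ is $\prod_a\gamma(\alpha_a-x)/\gamma(b_a-x)$, and its leading term at $z=1$ is $|z-1|^{2\kappa-2}/\gamma(\kappa)$. The poles at $x=\alpha_a$ and $x=b_a-1$ give the coefficients of $|z|^{2\alpha_a}$ at $0$ and of $|z|^{2b_a-2}$ at $\infty$. These are
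\[
\frac{\prod_{c\ne a}\gamma(\alpha_c-\alpha_a)}{\prod_c\gamma(b_c-\alpha_a)},\qquad
\frac{\prod_{c\ne a}\gamma(b_a-b_c)}{\prod_c\gamma(b_a-\alpha_c)}.
\]
On the other hand, the residues of \eqref{resolv} show that the coefficients of $y$ at $0$, $\infty$ and $1$ are
\[
D_{1,a}\frac{\prod_c(b_c-\alpha_a)}{\prod_{c\ne a}(\alpha_c-\alpha_a)},\qquad
D_{3,a}\frac{\prod_c(b_a-\alpha_c)}{\prod_{c\ne a}(b_a-b_c)},\qquad\kappa D_{2,1}.
\]
Put $\hat\gamma(x)=x\gamma(x)=\Gamma(1+x)/\Gamma(1-x)$. Up to a common factor,
\[
D_{1,a}=\frac{\prod_{c\ne a}\hat\gamma(\alpha_c-\alpha_a)}{\prod_c\hat\gamma(b_c-\alpha_a)},\qquad
D_{3,a}=\frac{\prod_{c\ne a}\hat\gamma(b_a-b_c)}{\prod_c\hat\gamma(b_a-\alpha_c)},\qquad
D_{2,1}=\frac1{\hat\gamma(\kappa)} .
\]
With $\omega(x)=x\,d\log\hat\gamma(x)$, formula \eqref{dC} now reads
\[
d\log\cT=\sum_{a,c}\omega(b_c-\alpha_a)-\omega(\kappa)-\sum_{a<c}\big(\omega(\alpha_a-\alpha_c)+\omega(b_a-b_c)\big).
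\]
The Barnes function satisfies $\omega(x)=d\log\Upsilon(x)+d(x^2)$. The quadratic terms cancel, since the sum of the squares of the arguments is $n\tr L_1^2+n\tr L_3^2+\kappa^2$ for the terms of either sign. This gives \eqref{FL} up to a constant.

Finally, replace $A(z)$ by $\epsilon A(z)$ and let $\epsilon\to0$. The data tend to $(O_j,0)$, for which the connection is trivial and $\cT=1$. The right-hand side of \eqref{FL} also tends to $1$. \qed

\subsection{Non-vanishing for generic fields}

A constant term could vanish through cancellation. The next statement excludes this.

\begin{proposition}\label{nonzero}
For momenta in general position the functional $\cZ$ is non-zero.
\end{proposition}
\begin{proof}
Let $\mathcal I$ be the set of holomorphic functions $f$ on $\cM$ such that $\langle ff'\rangle=0$ for all holomorphic $f'$. It is a closed ideal. By Stokes' theorem on the compact torus, $\langle\xi f+f\operatorname{div}_\Omega\xi\rangle=0$ for every holomorphic function $f$ and vector field $\xi$. Hence $\mathcal I$ is stable under vector fields.

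Suppose that $\mathcal I\ne0$. Since $\cM$ is smooth, affine and connected, the derivatives of a non-zero element have no common zero. By Cartan's theorem, a closed ideal without common zeros on a Stein manifold contains $1$. This contradicts $\langle1\rangle=1$, so $\mathcal I=0$.

Products of traces of monodromies span the regular functions, which are dense in the holomorphic ones. By Lemma \ref{exist}, there are therefore loops $\gamma_1,\dots,\gamma_r$ such that $\langle\cT\prod_k\tr M_{\gamma_k}\rangle\ne0$. Consider
\[
\Big\langle\cT\sum_{a_1,\dots,a_r}\det_{1\le k,l\le r}\frac{(\Psi(z_k)^{-1}\Psi(w_l))_{a_ka_l}}{z_k-w_l}\Big\rangle .
\]
The integrand is holomorphic on $\cM$, by Lemma \ref{entire} with extra punctures at $z_k,w_l$. The average is meromorphic in $z_k,w_l$ on the universal cover of the punctured sphere.

Its iterated residue at the points where each $w_k$ is the translate of $z_k$ by $\gamma_k$ is $\pm\langle\cT\prod_k\tr M_{\gamma_k}\rangle$. So the average is not identically zero. By Wick's rule, the coefficients of its expansion near $t_1$ are values of $\cZ$ on vectors of $\cV_{L_1}=\cF^0$, with primary fields elsewhere. One of these values is non-zero.
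\end{proof}

\subsection{$SL(2)$ and $SL(3)$ cases}

For $n=2$ every momentum $L_j=\diag(\lambda_j,-\lambda_j)$ is both regular and semi-degenerate. The module $\cV'_{L_j}$ is the Virasoro Verma module with $c=1$ and weight $\lambda_j^2$. The Ward identities reduce all three-point functions to \eqref{FL}, which is the constant of \cite{Sch,Zam} up to normalization.

\begin{corollary}
Liouville theory at $c=1$, with structure constants
\[
\mathbf C=\frac{\prod_{\pm,\pm}\Upsilon(\lambda_1\pm\lambda_2\pm\lambda_3)}{\Upsilon(2\lambda_1)\Upsilon(2\lambda_2)\Upsilon(2\lambda_3)}
\]
and intermediate momenta in $\R+i\eta$, $\eta\neq0$, is crossing symmetric for every $N$. That is, the iterated expansions \eqref{fact} converge for all pants decompositions by disjoint round circles, and give the same function.
\end{corollary}

For $n=3$ we can strengthen Proposition \ref{nonzero} to primary fields.

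\begin{proposition}
Let $n=3$ and $L=\diag(\frac13,0,-\frac13)$. Then $\mathbf C(L,L,L)>0$. In particular, the structure constant of three generic primary fields is not identically zero.
\end{proposition}
\begin{proof}
Here $M_j^3=1$, so $\cR$ consists of representations of the triangle group $\Z^2\rtimes\Z_3$. Its irreducible representations have dimension one or are induced from characters of $\Z^2$. Induction defines a regular map $\chi:(\C^*)^2\to\cR$. Away from three points it is an unramified covering of the smooth variety of irreducible classes.

Reducible triples are triangularizable, so they form a set of dimension at most $3+6=9$. The conjugates of the chart \eqref{chart} form a set of dimension $10$. Hence the generic point of the chart is irreducible, and the proofs of Proposition \ref{vol} and Lemma \ref{compare} apply to the variety of irreducible classes.

The form $\chi^*\Omega$ has neither zeros nor poles away from three points, so it is a monomial times $\Omega_0$. Thus $\mathbf C$ is the mean of $\cT\circ\chi$ over a torus. Since $\chi$ is regular, we may take the torus of unitary characters, where $\cT\ge0$. This torus contains the diagonal representation whose exponents are the three cyclic permutations of $L$. These add up to zero, so both bundles are trivial and $\cT\ne0$ at that point.
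\end{proof}

\begin{remark}
For $n\ge4$ we have shown that the analytic three-point functional of generic fields is non-zero, but not that its value on three primary fields is non-zero. For the unitary solution this is settled for all $n$ by Theorem \ref{U}.
\end{remark}

\end{document}
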